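# On word-hyperbolic right-angled reflection groups

Claude

*Autonomous unpublished manuscript*

*Abstract.* We prove that a word-hyperbolic right-angled reflection group in $\mathbb H^n$ has virtual cohomological dimension at most 5, for every $n$. In particular, the limit set of a convex cocompact right-angled reflection group has topological dimension at most 4. Groups of dimension 4 exist, and we do not decide whether dimension 5 occurs. We show, however, that the standard word-hyperbolic right-angled Coxeter groups of dimension 5 do not come from right-angled polyhedra in any $\mathbb H^n$.

**Contents**

Introduction
1. Preliminaries
2. Minimal subdiagrams
3. Absence of groups in dimensions ≥ 6
4. Groups in dimensions ≤ 5
5. Absence of pentagonal 4-manifolds

## Introduction

The reflections in the facets of a right-angled polyhedron $P\subset\mathbb H^n$ generate a discrete group $W$, which is a right-angled Coxeter group. Throughout the paper polyhedra have finitely many facets but may have infinite volume.

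Polyhedra of finite volume exist in small dimensions only. If $P$ is compact then $n\le4$, see [13]. For polyhedra of finite volume, the bounds $n\le14$ of Potyagailo and Vinberg [13] and $n\le12$ of Dufour [6] were recently improved by Kolpakov [11] to the sharp bound $n\le8$.

If the volume is infinite, there is no restriction on $n$. Its place is taken by the virtual cohomological dimension $\operatorname{vcd}W$, which equals $n$ for compact $P$. The class that generalizes cocompact groups is that of convex cocompact groups, and all of these are word-hyperbolic. Thus one may ask how large the dimension of a word-hyperbolic right-angled reflection group can be.

No bound follows from the abstract group structure. Januszkiewicz and Świątkowski [10] constructed word-hyperbolic right-angled Coxeter groups of every dimension, although the virtual Poincaré duality groups among them have dimension at most 4. Every word-hyperbolic right-angled Coxeter group acts as a convex cocompact reflection group on some pseudo-Riemannian hyperbolic space [3]. Word-hyperbolic Coxeter groups that are not reflection groups in any $\mathbb H^n$ were found by Felikson and Tumarkin [8], but their examples are not right-angled. We know of no earlier bound on the dimension that is independent of $n$.

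In this paper we prove that $\operatorname{vcd}W\le5$ for every word-hyperbolic right-angled reflection group (Theorem 1). The right-angled 120-cell gives a group of dimension 4, so the maximum is either 4 or 5. We are not able to decide which, but we obtain two restrictions on groups of dimension 5. The polyhedron must have two non-adjacent facets whose hyperplanes are at distance less than $\log2$ (Theorem 2). Furthermore, its nerve cannot be a manifold quotient of the regular tessellation $\{3,3,3,5\}$ (Theorem 3).

Section 1 collects the necessary facts on diagrams and nerves. In Section 2 we study minimal subdiagrams carrying homology. In Section 3 we combine these with a successive choice of the facets farthest from a fixed point. The choice of a farthest facet goes back to Nikulin [12], and it was iterated for right-angled polytopes by Kolpakov [11]. In our setting minimal subdiagrams play the part that faces play in [11]. Sections 4 and 5 deal with the remaining dimensions.

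## 1. Preliminaries

### Polyhedra and diagrams

**1.** We realize $\mathbb H^n$ as one sheet of the hyperboloid $(x,x)=-1$ in $\mathbb R^{n,1}$. A *future vector* is a nonzero vector in the closed convex cone spanned by this sheet. For such a vector put $|x|=\sqrt{-(x,x)}$. A sum of future vectors is a future vector, and any two future vectors satisfy
$$-(x,x')\ge|x|\,|x'|.\tag{1}$$

A *right-angled polyhedron* is a set
$$P=\{x\in\mathbb H^n : (x,e)\le0\ \text{ for all } e\in\Sigma\}$$
with non-empty interior, where $\Sigma$ is a finite set of vectors with $(e,e)=1$ such that, for distinct $e,e'\in\Sigma$, either $(e,e')=0$ or $(e,e')\le-1$. The corresponding reflections generate a discrete group $W$. It is the right-angled Coxeter group in which two generators commute exactly when their vectors are orthogonal, see [15].

**2.** We regard $\Sigma$ as a *diagram*. Its nodes are the vectors, and two non-orthogonal nodes are *joined* by an edge of weight
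$$w(e,e')=-(e,e')\ge1.$$
The weight is the hyperbolic cosine of the distance between the two hyperplanes. All subdiagrams are induced ones. For a node $v$ of a subdiagram $\Delta$, we write $\Delta_v$ for the subdiagram formed by the nodes of $\Delta$ orthogonal to $v$.

**3.** Fix an interior point $z$ of $P$. The *height* of a vector $x$ is $h(x)=-(z,x)$. Every node has positive height. A vector with $(x,x)\le0$ is a future vector if and only if its height is positive.

### Nerves and dimension

The *nerve* $N(\Delta)$ of a subdiagram $\Delta$ is the simplicial complex whose simplices are the sets of mutually orthogonal nodes of $\Delta$. It is a flag complex, and the link of a vertex $v$ is $N(\Delta_v)$.

**Proposition 1.1** (Gromov, Moussong; see [5], Cor. 12.6.3). *The group $W$ is word-hyperbolic if and only if any two disjoint edges of $\Sigma$ are joined by an edge. Equivalently, $N(\Sigma)$ has no chordless cycle of length 4.*

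In particular, $W$ is word-hyperbolic if all weights exceed 1. Indeed, two disjoint edges $ab$ and $cd$ that are not joined would give orthogonal timelike vectors $a+b$ and $c+d$.

**Proposition 1.2** ([5], Cor. 8.5.5). *The dimension $\operatorname{vcd}W$ is the largest $d$ such that $\widetilde H^{d-1}(N(\Sigma\setminus S);\mathbb Z)\ne0$ for some simplex $S$ of $N(\Sigma)$, possibly empty.*

**Proposition 1.3** ([1]). *If $W$ is infinite and word-hyperbolic, then its Gromov boundary has topological dimension $\operatorname{vcd}W-1$.*

## 2. Minimal subdiagrams

In this section $W$ is word-hyperbolic, and homology is taken with coefficients in a fixed field. We call a subdiagram $\Delta$ *$k$-minimal* if $\widetilde H_{k-1}(N(\Delta))\ne0$ while this group vanishes for every proper subdiagram. For example, a 1-minimal diagram consists of two joined nodes.

The next lemma is a standard tool in the theory of edge ideals [4]. See [2] for the relation of that theory to Coxeter groups.

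**Lemma 2.1.** *Let $\Delta$ be $k$-minimal, $k\ge2$, and let $v$ be any node of $\Delta$. Then $v$ is joined with some node of $\Delta$, and $\Delta_v$ contains a $(k-1)$-minimal subdiagram.*

*Proof.* If $v$ were joined with no node, $N(\Delta)$ would be a cone, which is impossible.

The complex $N(\Delta)$ is the union of $N(\Delta\setminus v)$ and the star of $v$, and these intersect in $N(\Delta_v)$. The star is contractible, and $\widetilde H_{k-1}(N(\Delta\setminus v))=0$ by minimality. Hence the Mayer–Vietoris map
$$\widetilde H_{k-1}(N(\Delta))\to\widetilde H_{k-2}(N(\Delta_v))$$
is injective, and its target is nonzero. It remains to take a smallest subdiagram of $\Delta_v$ with nonzero homology in this degree. ∎

**Lemma 2.2.** *The nerve of a 2-minimal diagram is a cycle of length at least 5.*

*Proof.* Take a shortest simple cycle in the nerve with nonzero homology class. It has no chord, since a chord would express the class as a sum of classes of two shorter cycles. Its length is not 3, since the nerve is flag, and it is not 4 by Proposition 1.1. By minimality, it passes through all the nodes. ∎

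The following lemma can also be deduced from the regularity bound for (gap, diamond)-free graphs in [7]. We give a direct proof.

**Lemma 2.3.** *A 3-minimal diagram $\Delta$ contains three mutually joined nodes.*

*Proof.* Choose a node $v\in\Delta$. By Lemmas 2.1 and 2.2, $\Delta_v$ contains a subdiagram $C$ whose nerve is a cycle $a_1,\dots,a_m$ with $m\ge5$. If $m\ge6$, the nodes $a_1,a_3,a_5$ are mutually joined.

Let $m=5$, and let $u\in\Delta$ be a node joined with $v$. Then $u\notin C$. Suppose that two nodes $a,b\in C$ orthogonal to $u$ are joined. Then the edges $ab$ and $uv$ are disjoint and not joined, which contradicts Proposition 1.1.

So the nodes of $C$ orthogonal to $u$ are mutually orthogonal, and we may assume that they lie in $\{a_4,a_5\}$. Then $u,a_1,a_3$ are mutually joined. ∎

## 3. Absence of groups in dimensions ≥ 6

Let $W$ be word-hyperbolic, and suppose that $d=\operatorname{vcd}W\ge2$. By Proposition 1.2, the nerve of some subdiagram has nonzero integral cohomology in degree $d-1$. This group is finitely generated, so its reduction modulo some prime $p$ is nonzero. By the universal coefficient theorem, $\Sigma$ contains a $d$-minimal subdiagram over $\mathbb F_p$. From now on we work over this field.

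**Lemma 3.1.** *For every $j$ with $1\le j\le d-1$ there are mutually orthogonal nodes $e_1,\dots,e_j$ and a $(d-j)$-minimal subdiagram $\Delta$ such that*
$$(f,e_i)=0,\qquad h(f)\le h(e_i)\qquad\text{for all } f\in\Delta,\ 1\le i\le j.$$

*Proof.* Let $\Delta^0$ be a $d$-minimal subdiagram. Given $\Delta^{i-1}$, let $e_i$ be one of its nodes of greatest height. By Lemma 2.1, the nodes of $\Delta^{i-1}$ orthogonal to $e_i$ contain a $(d-i)$-minimal subdiagram $\Delta^i$. The diagrams $\Delta^i$ are nested, so $\Delta=\Delta^j$ has the required properties. ∎

**Lemma 3.2.** *In the notation of Lemma 3.1, let $f_1,\dots,f_r$ be mutually joined nodes of $\Delta$. Then*
$$2\sum_{a<b}w(f_a,f_b)<r+\frac{r^2}{j}.$$

*Proof.* Put $f=f_1+\dots+f_r$, $e=e_1+\dots+e_j$ and $t=h(f)/h(e)$. Then $0<t\le r/j$.

The vector $x=f-te$ is orthogonal to $z$. It is nonzero, since $(x,e_1)=-t$. The form is positive definite on $z^\perp$, and therefore
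$$0<(x,x)=r-2\sum_{a<b}w(f_a,f_b)+t^2j\le r-2\sum_{a<b}w(f_a,f_b)+\frac{r^2}{j}.\qquad∎$$

**Theorem 1.** *Let $W$ be the reflection group of a right-angled polyhedron in $\mathbb H^n$, where $n$ is arbitrary. If $W$ is word-hyperbolic, then $\operatorname{vcd}W\le5$.*

*Proof.* Suppose that $d\ge6$, and apply Lemma 3.1 with $j=d-3\ge3$. The diagram $\Delta$ is 3-minimal, so by Lemma 2.3 it contains three mutually joined nodes. All weights are at least 1. Thus Lemma 3.2 gives
$$6<3+\frac9j\le6,$$
which is impossible. ∎

**Corollary 3.1.** *Let $W$ be a convex cocompact right-angled reflection group in $\mathbb H^n$. Then its limit set has topological dimension at most 4. No subgroup of $W$ is the fundamental group of a closed aspherical manifold of dimension at least 6.*

*Proof.* The group $W$ is word-hyperbolic, and its limit set is homeomorphic to its Gromov boundary. So the first claim follows from Theorem 1 and Proposition 1.3. The second holds because $\operatorname{vcd}$ does not increase on passing to a subgroup. ∎

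In particular, the groups of [10] of dimension at least 6 do not come from right-angled polyhedra in any hyperbolic space.

## 4. Groups in dimensions ≤ 5

In the remaining dimensions the same argument bounds the distances between mirrors. Denote by $c$ the least weight of an edge of $\Sigma$, and put $\tau=(1+\sqrt5)/2$.

**Lemma 4.1.** *A subdiagram whose nerve is a cycle of length 5 has an edge of weight at most $\tau$.*

*Proof.* Such a diagram is itself a 5-cycle. Let $w_1,\dots,w_5$ be its consecutive weights, with indices taken modulo 5. The Gram determinant of the path with weights $w_{k-1},w_k,w_{k+1}$ equals
$$(w_{k-1}^2-1)(w_{k+1}^2-1)-w_k^2.$$
The Gram matrix is not positive definite and has at most one negative eigenvalue, so this determinant is not positive.

Multiplying the five resulting inequalities, we get $\prod(w_k^2-1)\le\prod w_k$. Hence $w_k^2-1\le w_k$ for some $k$, that is, $w_k\le\tau$. ∎

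**Theorem 2.** *Let $W$ be a word-hyperbolic right-angled reflection group of dimension $d=\operatorname{vcd}W$. Then*

| $d$ | 2 | 3 | 4 | 5 |
|---|---|---|---|---|
| bound | $c<3$ | $c<2$ | $c\le\tau$ | $c<5/4$ |

*The first three constants are best possible. In particular, if any two non-orthogonal facet hyperplanes are at distance at least $\log2$, then $\operatorname{vcd}W\le4$, and this bound is attained.*

*Proof.* Lemmas 3.1 and 3.2 with $j=d-1$ and $r=2$ give $c<1+2/(d-1)$. This settles $d=2$ and $d=3$.

Let $d=4$ or $5$, and take $j=2$. If $\Delta$ contains three mutually joined nodes, then $6c<3+9/2$, so $c<5/4$. For $d=5$ this is always the case by Lemma 2.3. For $d=4$ it is the case unless the nerve of $\Delta$ has length 5 (Lemma 2.2), and then Lemma 4.1 applies. Note also that $5/4=\cosh(\log2)$.

It remains to give examples. Consider a regular right-angled polytope in which the centres of adjacent facets subtend the angle $\alpha$ at the centre. Two facets whose centres subtend an angle $\theta>\alpha$ have weight
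$$\frac{\cos\alpha-\cos\theta}{1-\cos\alpha}.$$
For the regular right-angled $m$-gon this gives $d=2$ and $c=1+2\cos(2\pi/m)$, which tends to 3. For the right-angled 120-cell we have $\alpha=\pi/5$, and the next angle is $\pi/3$. This gives $d=4$ and $c=\tau$.

For $d=3$, let $m\ge5$ and $\zeta=e^{2\pi i/m}$. Consider the unit spheres in $\mathbb C^3=\mathbb R^6$ centred at the points
$$\frac{(\zeta^{a_1},\zeta^{a_2},\zeta^{a_3})}{|\zeta-1|},\qquad a_i\in\mathbb Z/m,\quad a_1+a_2+a_3=0.$$
Let $P$ be the region above the corresponding hemispheres in the upper half-space model of $\mathbb H^7$. Two spheres with centres at distance $\rho$ have normals with product $1-\rho^2/2$.

If the triples differ by a permutation of $(1,-1,0)$, then $\rho^2=2$ and the spheres are orthogonal. Otherwise the difference has either three nonzero entries, not all equal to $\pm1$, or two nonzero entries, neither equal to $\pm1$. In both cases $\rho^2\ge2+4\cos^2(\pi/m)$.

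Thus $P$ is right-angled and $c\ge2\cos^2(\pi/m)>1$, so $W$ is word-hyperbolic. The nerve is a triangulated 2-torus, and $d=3$ by Proposition 1.2. As $m$ grows, $c$ tends to 2. ∎

## 5. Absence of pentagonal 4-manifolds

We call a triangulated closed 4-manifold *pentagonal* if the link of every triangle is a cycle of length 5. Suitable compact quotients of the tessellation $\{3,3,3,5\}$ of $\mathbb H^4$ are pentagonal flag complexes without chordless 4-cycles, see [14]. By Propositions 1.1 and 1.2, they define word-hyperbolic right-angled Coxeter groups of dimension 5.

We show that none of these groups comes from a right-angled polyhedron. To every 4-simplex we assign a future vector in such a way that all these vectors add up to zero. The summation over links is in the spirit of Garland's method [9].

Suppose that $N(\Sigma)$ is a pentagonal 4-manifold, and let $S=\{e_1,\dots,e_5\}$ be a 4-simplex. Denote by $f_i$ the remaining vertex of the other 4-simplex containing $S\setminus e_i$.

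The link of the triangle $S\setminus\{e_i,e_j\}$ is a pentagon with four consecutive vertices $f_j,e_i,e_j,f_i$. Since the nerve is flag, non-consecutive vertices of this pentagon are joined in $\Sigma$. So we may put
$$w_i=w(e_i,f_i),\qquad w_{ij}=w(f_i,f_j),\qquad y_i=\frac{w_i-1}{w_i+1},$$
and
$$\sigma_i=\frac{2(f_i+w_ie_i)}{1+w_i},\qquad \sigma=\sigma_1+\dots+\sigma_5.$$
Each $\sigma_i$ is orthogonal to all nodes of $S$, has positive height, and satisfies $(\sigma_i,\sigma_i)=-4y_i$. Hence it is a future vector. For $i\ne j$ we have
$$a_{ij}:=-(\sigma_i,\sigma_j)=(1-y_i)(1-y_j)w_{ij}.$$
Therefore
$$|\sigma|^2=2\sum_{i<j}q_{ij},\qquad\text{where }\ q_{ij}=a_{ij}+\frac{y_i+y_j}{2}.$$
Finally, define
$$\varphi(w)=\frac35\min\Big(\frac{w-1}{w+1},\frac12\Big),\qquad r_{ij}=1+\varphi(w_{ij})-\frac{\varphi(w_i)+\varphi(w_j)}2.$$
Note that $0\le\varphi\le0.3$ and $r_{ij}\ge0.7$.

**Lemma 5.1.** $\ |\sigma|^2\ge2\sum_{i<j}r_{ij}^2$.

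*Proof.* We have to show that $\sum_{i<j}(q_{ij}-r_{ij}^2)\ge0$. Call an index $i$ *short* if $y_i\le1/2$, and *long* otherwise. We consider three kinds of pairs.

**Case 1:** *$i$ and $j$ are both short.* Put $s=y_i+y_j$ and $t=\frac53\varphi(w_{ij})\in[0,\frac12]$. Then
$$r_{ij}=1-0.3s+0.6t,\qquad w_{ij}\ge\frac{1+t}{1-t}\ge1+2t+2t^2.$$
Since $2(1-y_i)(1-y_j)\ge0.5>0.36$, the terms in $t^2$ may be discarded. We obtain $q_{ij}-r_{ij}^2\ge F$, where
$$F=(1-y_i)(1-y_j)(1+2t)+\frac s2-(1-0.3s)(1-0.3s+1.2t).$$
The function $F$ is concave in each of $y_i,y_j,t$ separately. So its minimum on $[0,\frac12]^3$ is attained at a vertex of the cube. The values at the vertices are as follows.

| $\{y_i,y_j\}$ | $\{0,0\}$ | $\{0,\frac12\}$ | $\{\frac12,\frac12\}$ |
|---|---|---|---|
| $t=0$ | 0 | 0.0275 | 0.26 |
| $t=\frac12$ | 0.4 | 0.0175 | 0.09 |

Thus $q_{ij}-r_{ij}^2\ge0$.

**Case 2:** *$i$ and $j$ are both long.* Then $r_{ij}\le1$, and (1) gives $a_{ij}\ge4\sqrt{y_iy_j}\ge2$. Hence $q_{ij}-r_{ij}^2\ge1.5$.

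**Case 3:** *$i$ is long and $j$ is short.* Then $r_{ij}\le1.15$, and so
$$q_{ij}-r_{ij}^2\ge a_{ij}+0.25-1.3225\ge a_{ij}-1.1.$$

Let $k$ be the number of short indices. If $k=0$ or $k=5$, Case 3 does not occur and the lemma is proved. Otherwise let $\sigma'$ be the sum of the $\sigma_j$ with $j$ short. Summing over short indices, we have
$$|\sigma'|^2\ge4\sum_j y_j+2\sum_{j<l}(1-y_j)(1-y_l).$$
The right-hand side is affine in each variable. So it is least when some $m$ of the $y_j$ equal $\frac12$ and the others vanish, and its value is then
$$k(k-1)+(3-k)m+\frac{m(m-1)}4.$$
For $k=2,3,4$ this is at least $2$, $6$, $10.5$ respectively.

For a long index $i$ we have $|\sigma_i|\ge\sqrt2$. By (1),
$$\sum_{j\text{ short}}a_{ij}\ \ge\ 2,\ \ \sqrt{12},\ \ \sqrt{21}\qquad\text{for } k=2,3,4\text{ respectively}.$$

- If $k=3$ or $4$, this bound exceeds $1.1k$, so the total contribution of Case 3 is positive.
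- If $k=2$, Case 3 contributes at least $3(2-2.2)=-0.6$, while Case 2 contributes at least $4.5$.
- If $k=1$, Case 3 contributes at least $-4.4$, while Case 2 contributes at least $9$.

This proves the lemma. ∎

For $l=1,\dots,5$ put $b_l=\frac13\sum r_{ij}$, where the sum runs over the six pairs $\{i,j\}$ not containing $l$. Define
$$x_S=\sigma-\sum_{l=1}^5b_le_l.$$

**Lemma 5.2.** *The vector $x_S$ is a future vector.*

*Proof.* By the Cauchy–Schwarz inequality, $b_l^2\le\frac23\sum r_{ij}^2$, with the sum over the same six pairs. Each pair occurs for three values of $l$. So Lemma 5.1 gives
$$\sum_l b_l^2\le2\sum_{i<j}r_{ij}^2\le|\sigma|^2.$$
Since $\sigma$ is orthogonal to the $e_l$, we obtain $(x_S,x_S)\le0$. Moreover, $\sigma$ is a timelike future vector and $(x_S,\sigma)=-|\sigma|^2<0$. Hence $x_S$ is a future vector. ∎

**Lemma 5.3.** *The sum of the vectors $x_S$ over all 4-simplices $S$ is zero.*

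*Proof.* For a simplex $T$, denote by $[T]$ the sum of its nodes.

A tetrahedron lies in two 4-simplices. Let $e$ and $f$ be their remaining vertices, and let $w=w(e,f)$. The two corresponding vectors $\sigma_i$ add up to
$$\frac{2(f+we)+2(e+wf)}{1+w}=2(e+f).$$
Summing over all tetrahedra, we get $\sum_S\sigma=2\sum_S[S]$.

On the other hand,
$$\sum_l b_le_l=\frac13\sum_{i<j}r_{ij}\,[S\setminus\{e_i,e_j\}].$$
Fix a triangle $T$, and consider the five 4-simplices containing it. Among the five corresponding numbers $r_{ij}$, the weight of each diagonal of the link of $T$ occurs once in the role of $w_{ij}$ and twice in the role of $w_i$ or $w_j$. Hence these five numbers add up to 5.

Thus $\sum_S\sum_l b_le_l$ does not change if every $r_{ij}$ is replaced by 1. After this replacement every $b_l$ equals 2, so the sum is again $2\sum_S[S]$. ∎

**Theorem 3.** *A pentagonal 4-manifold is not the nerve of a right-angled polyhedron in $\mathbb H^n$ for any $n$.*

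*Proof.* By Lemma 5.2 every $x_S$ has positive height. This contradicts Lemma 5.3. ∎
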